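\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Sampling from Maximum Entropy Distributions in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider sampling from a Gibbs distribution that is specified by its moments, with its parameters unknown. For the hard-core model on a bounded-degree graph with $n$ vertices, the best previous bounds for total variation error $\eps$ were $\widetilde O(n/\eps)$ for a prescribed density and $\widetilde O(n^2/\eps^2)$ for prescribed vertex marginals. We solve both problems in expected time $O(n\log^2(n/\eps))$, at all subcritical densities and throughout the uniqueness regime respectively. The same bound holds for a general class of spin systems with coupling independence. It includes the Ising model specified by its magnetizations and edge correlations, and random matchings with prescribed edge marginals.

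The algorithm never learns the parameters accurately. It runs gradient descent on a vector that it sees only through independent Gaussian noise, and it keeps the noise at a fixed level by using the contraction of the descent. We also show that learning the parameters with comparable speed and accuracy would give an almost-linear-time algorithm for triangle detection. Unless such an algorithm exists, sampling from a maximum entropy distribution is strictly easier than learning it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A high-dimensional distribution is often described by the averages it should have. Among all distributions with those averages, the standard choice is the one of largest entropy \cite{Jay57}. It is a Gibbs distribution, with one parameter for each prescribed average, but the parameters are determined only implicitly.

The basic example in this paper is the \emph{hard-core model} on a graph $G=(V,E)$ with $n$ vertices and maximum degree at most $\Delta$. It gives each independent set $\sigma$ a probability proportional to $\prod_{v\in\sigma}\lambda_v$, where the $\lambda_v>0$ are the \emph{fugacities}. We write $\mu_G^{m}$ for the hard-core measure with vertex marginals $m=(m_v)_{v\in V}$. We write $\mu_G^\alpha$ for the one with uniform fugacity and density $\E|\sigma|/n=\alpha$. The relevant thresholds are
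\[
\lambda_c(\Delta)=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^\Delta},
\qquad
\alpha_c(\Delta)=\frac{\lambda_c(\Delta)}{1+(\Delta+1)\lambda_c(\Delta)}.
\]
With a known fugacity below $\lambda_c(\Delta)$, Glauber dynamics produces a sample with total variation error $\eps$ in $O(n\log(n/\eps))$ steps \cite{CLV21}.

When only $m$ or $\alpha$ is known, the classical method first computes the fugacities by convex optimization and then samples; see \cite{SV14,DKSS21} for algorithms and \cite{BGS14,Mon15} for hardness results. This is expensive. To reach error $\eps$, a typical coordinate has to be found to within about $\eps/\sqrt n$, and estimating marginals that accurately takes about $n/\eps^2$ samples.

Abbaszadeh Minab, Caputo, Chen, Morellini and Sinclair \cite{ACCMS26} recently proposed avoiding the fugacities altogether, using particle systems derived from nonlinear exchange dynamics. Their algorithms take time $\widetilde O(n/\eps)$ for a prescribed density and $\widetilde O(n^3/\eps^4)$ for prescribed marginals. They compare the latter with gradient descent, for which they prove the bound $\widetilde O(n^2/\eps^2)$, and ask whether their method can match it. Behind this lies a more basic question:
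\begin{itemize}
\item \emph{Can a maximum entropy distribution be sampled about as quickly as a Gibbs distribution whose parameters are known?}
\end{itemize}
We show that it can. Running times are counted with unit cost for real arithmetic, elementary functions, and uniform or Gaussian random numbers. Throughout, $n\ge2$ and $0<\eps\le1/2$.

\subsection{Sampling with prescribed density or marginals}

\begin{theorem}\label{thm:hc}
Fix $\Delta\ge3$ and $\delta\in(0,1)$. On graphs with $n$ vertices and maximum degree at most $\Delta$, each of the following distributions can be sampled with total variation error $\eps$ in expected time $O(n\log^2(n/\eps))$.
\begin{enumerate}[label=(\arabic*)]
\item $\mu_G^\alpha$, given a density $\alpha$ with $\delta\le\alpha\le(1-\delta)\alpha_c(\Delta)$.
\item $\mu_G^m$, given any marginal vector $m$ whose unknown fugacities lie in $[\delta,(1-\delta)\lambda_c(\Delta)]$.
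\end{enumerate}
In particular, \textup{(2)} applies whenever $\delta\le m_v\le(1-\delta)\alpha_c(\Delta)$ for all $v$. On bipartite graphs the same bound holds whenever $\delta\le m_v\le(1-\delta)/\Delta$ for all $v$.
\end{theorem}

The running time is optimal up to logarithmic factors. The range in (1) is also optimal: for $\alpha_c(\Delta)<\alpha<1/(\Delta+1)$ there is no polynomial-time sampler unless $\mathrm{NP}=\mathrm{RP}$ \cite[Section 5.2]{ACCMS26}. The best earlier bounds we know are those of \cite{ACCMS26}, shown in the first two rows below.
\[
\begin{array}{l|cc}
 & \text{prescribed density} & \text{prescribed marginals}\\ \hline
\text{learning the fugacities} & \widetilde O(n/\eps^2) & \widetilde O(n^2/\eps^2)\\
\text{particle systems} & \widetilde O(n/\eps) & \widetilde O(n^3/\eps^4)\\
\text{Theorem \ref{thm:hc}} & O(n\log^2(n/\eps)) & O(n\log^2(n/\eps))
\end{array}
\]

\subsection{General moment constraints}
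Theorem~\ref{thm:hc} is a special case of our main result. Consider a spin system on a bounded-degree graph, with parameters on vertices and edges, and prescribe linear combinations of its vertex and edge marginals. Suppose that the unknown parameter vector $\theta^*$ lies well inside a known box on which the model satisfies \emph{coupling independence}. This is a standard form of correlation decay: changing one pinned spin changes a bounded number of other spins in expectation. Assumption~\ref{ass:main} states these conditions precisely.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:main}, the maximum entropy distribution $\mu_{\theta^*}$ can be sampled with total variation error $\eps$ in expected time $O(n\log^2(n/\eps))$.
\end{theorem}

\begin{corollary}\label{cor:models}
Fix $\Delta\ge3$ and $\delta\in(0,1)$. The bound of Theorem~\ref{thm:main} holds for the following problems on graphs of maximum degree at most $\Delta$.
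\begin{enumerate}[label=(\arabic*)]
\item Sample from an unknown Ising model, given its magnetizations and edge correlations, provided that its fields satisfy $|B_v|\le1/\delta$ and its couplings satisfy $(\Delta-1)\tanh|J_e|\le1-\delta$.
\item Sample from the maximum entropy distribution on matchings with given edge marginals $m_e\ge\delta$, provided that $m/(1-\delta)$ lies in the matching polytope.
\end{enumerate}
\end{corollary}

\subsection{Sampling versus learning}
One might hope to obtain these bounds from a faster algorithm for the parameters. Our last result is evidence that this is impossible, even at very low density.

\begin{theorem}\label{thm:hard}
Let $a=2^{-20}$. Suppose that an algorithm, given a bipartite graph of maximum degree $3$ on $n$ vertices and an accuracy $\eps$, runs in time $n^{1+o(1)}\eps^{-o(1)}$. Suppose also that, with probability at least $2/3$, it outputs fugacities whose hard-core measure is within total variation distance $\eps$ of the one with all marginals equal to $a$. Then triangles in graphs with $M$ edges can be detected in randomized time $M^{1+o(1)}$, in the same model of computation.
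\end{theorem}

The nonexistence of such a triangle algorithm is a standard hypothesis in fine-grained complexity \cite{AV14}. The instances in Theorem~\ref{thm:hard} are covered by Theorem~\ref{thm:hc}, so under this hypothesis sampling is easier than learning.

\subsection{Gradient descent on Gaussian readings}
Call a sample from $\cN(x,N^{-1}\Id)$ a \emph{reading} of the vector $x$ at \emph{precision} $N$. Gradient descent on the dual of the entropy maximization problem has iterates $\theta_t$ that approach $\theta^*$ geometrically. Our algorithm never knows $\theta_t$. It holds only a reading of $\theta_t$ at precision $N\asymp\log(n/\eps)$, and in each round converts it into a reading of $\theta_{t+1}$. A reading is a crude estimate, but its noise is centered and independent across coordinates. We maintain these properties up to a total variation error that is exponentially small in $N$. After $O(\log(n/\eps))$ rounds we have a reading of $\theta^*$, and we show that this is enough to sample from $\mu_{\theta^*}$.

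The natural way to evaluate a nonlinear function of an unknown vector is to turn the reading into biased coins and apply a Bernoulli factory. This loses a constant factor of precision in each round, and so a polynomial factor overall. We instead split the gradient step into a linear map and a small remainder. The linear map acts exactly on Gaussians, and since it is a contraction it \emph{gains} precision. The gain pays for the coins spent on the remainder.

The remainder depends on parameters at all distances, and we evaluate it with a subcritical branching process. Subcriticality bounds the number of coins used by one evaluation. It does not prevent many evaluations from asking for coins at the same coordinate, and on graphs of exponential growth this is a real obstacle. We overcome it using the fact that the moment map is a gradient: each term of the log-partition function can be generated from any of its coordinates, and we choose among them by a degeneracy ordering.

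Several ingredients come from earlier work. Coupling independence was introduced by Chen and Zhang \cite{CZ23}. The decay estimates in Lemma~\ref{lem:decay} follow ideas of Chen, Feng, Guo, Zhang and Zou \cite{CFGZZ24}, and Shao and Shi \cite{SS26} use a recursion across spheres, like ours, to prove zero-freeness. Recursive local samplers for known parameters appear in \cite{AJ22,CCLZ26}. We use the Bernoulli factory of Nacu and Peres \cite{NP05}, and the exponential factory and Bernoulli race of \cite{DHKN21}. Cloning Gaussians and converting coins to Gaussians are familiar from average-case reductions \cite{BBH18}.

In the log-concave setting, Chen, Chewi, Daskalakis and Rakhlin \cite{CCDR26} showed that stochastic gradients suffice for sampling with polylogarithmic dependence on the accuracy. As far as we recall, means observed through Gaussian noise are also used in a 2026 preprint of OpenAI on the query complexity of log-concave sampling. The main new step here is the gradient iteration at constant precision in Section~\ref{sec:descent}.

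\section{Preliminaries and basic properties}

\subsection{Spin systems, features, and moments}
The spins are $0,1,\dots,q-1$. Each edge of $G$ has a set of forbidden pairs of \emph{nonzero} spins, and $\Omega$ is the set of configurations with no forbidden pair. A \emph{feature} is the indicator of an event $\{\sigma_v=a\}$ with $a\ne0$, or of an event $\{\sigma_u=a,\sigma_v=a'\}$ with $uv$ an edge and $(a,a')$ an allowed pair of nonzero spins. We fix a family $\phi=(\phi_i)_{i\in I}$ of distinct features and let $S_i$ be the set of one or two vertices on which $\phi_i$ depends. For $\theta\in\R^I$ put
\[
\mu_\theta(\sigma)=e^{\langle\theta,\phi(\sigma)\rangle-A(\theta)}\quad(\sigma\in\Omega),\qquad
m(\theta)=\nabla A(\theta)=\E_{\mu_\theta}\phi,\qquad
\Sigma(\theta)=\nabla^2A(\theta)=\Cov_{\mu_\theta}(\phi).
\]
A \emph{pinning} $\tau$ is a partial configuration with no forbidden pair. The vertices it does not assign are \emph{free}, and $\mu^\tau_\theta$ is the conditional measure. Replacing spins of a pinning by $0$, or extending it by zeros, gives another pinning.

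The letters $c$ and $C$ denote positive constants that may change from line to line. Unless stated otherwise, these and the constants in $O(\cdot)$ depend only on $q$, $\Delta$ and the constants $K,C_0,\delta$ of Assumption~\ref{ass:main}. In particular $|I|=O(n)$.

\begin{lemma}\label{lem:basic}
There are constants $b,c_0\in(0,1)$ such that the following hold for all $\theta\in[-K,K]^I$.
\begin{enumerate}[label=(\alph*)]
\item If $v$ is free under $\tau$ and $\tau\cup\{v\mapsto a\}$ is a pinning, then $\mu_\theta^\tau(\sigma_v=a)\ge b$.
\item $\Sigma(\theta)\succeq c_0\Id$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given all other spins, each allowed spin at a vertex has probability at least $b_0=q^{-1}e^{-2K(\Delta+1)}$, and $0$ is always allowed. Setting the free neighbors of $v$ to $0$ gives (a) with $b=b_0^{\Delta+1}$.

For (b), fix $z\in\R^I$. Partition $I$ into $O(1)$ classes such that the sets $S_i$ within a class are at distance at least $2$ from each other. Choose a class $I'$ with $\sum_{i\in I'}z_i^2\ge c\|z\|_2^2$, and condition on the spins outside $\bigcup_{i\in I'}S_i$. The blocks $\sigma_{S_i}$ become independent, and $\langle z,\phi\rangle$ is a sum of functions $f_i(\sigma_{S_i})$. With probability at least $b_0^{2\Delta}$, all outside neighbors of $S_i$ have spin $0$. On that event $z_i$ equals $f_i(a)-f_i(0)$ or $f_i(a,a')-f_i(a,0)-f_i(0,a')+f_i(0,0)$, and each configuration listed has conditional probability at least $b_0^2$. Hence $f_i$ has conditional variance at least $cz_i^2$. Now apply the law of total variance.
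\end{proof}

\subsection{Coupling independence}
Let $W_1$ be the Wasserstein distance for the Hamming metric. A \emph{query} is a triple $\pi=(\tau,v,a)$, where $v$ is free under $\tau$, $a\ne0$, and $\tau\cup\{v\mapsto a\}$ is a pinning. We say that $\mu_\theta$ is \emph{$C_0$-coupling independent} if
\[
W_1\bigl(\mu_\theta^{\tau,v\mapsto a},\,\mu_\theta^{\tau,v\mapsto0}\bigr)\le C_0
\qquad\text{for every query }(\tau,v,a).
\]
For a box $\cB=\prod_i[\theta_i^-,\theta_i^+]$ and $s\ge0$, write $\cB_s=\prod_i[\theta_i^-+s,\theta_i^+-s]$.

\begin{assumption}\label{ass:main}
The algorithm is given the spin system, a box $\cB\subseteq[-K,K]^I$, vectors $\theta^0,m^*\in\R^I$, and an orthogonal projection $\Pi$ of $\R^I$ that can be applied in time $O(n)$. These satisfy:
\begin{enumerate}[label=(\roman*)]
\item $\mu_\theta$ is $C_0$-coupling independent for every $\theta\in\cB$;
\item there is a vector $\theta^*\in\cB_\delta$, not given to the algorithm, with $\Pi(\theta^*-\theta^0)=\theta^*-\theta^0$ and $\Pi m(\theta^*)=\Pi m^*$.
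\end{enumerate}
\end{assumption}

The function $\log(\mu_{\theta^*}/\mu_{\theta^0})$ has the same mean under every distribution $p$ with $\Pi\,\E_p\phi=\Pi m^*$. Therefore $\mu_{\theta^*}$ is the unique such distribution that minimizes relative entropy with respect to $\mu_{\theta^0}$. For $\theta^0=0$ it is the maximum entropy distribution. Taking $\Pi=\Id$ prescribes all moments, and taking $\Pi$ to be the projection onto constant vectors prescribes only their average.

\subsection{Readings and coins}
A reading of $x$ at precision $N$ can be \emph{split}, without knowledge of $x$, into independent readings at precisions $N_1,\dots,N_k$ whenever $\sum_jN_j\le N$. Indeed, $N$ times the reading is distributed as the value at time $N$ of a Brownian motion with drift $x$. The bridge to that value does not depend on $x$, so we can sample it and take increments. This costs $O(k)$ per coordinate.

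An \emph{$x$-coin} is a $\{\pm1\}$-valued random variable with mean $x$. Products of independent coins give coins for monomials. A random choice of monomial then gives a coin for any power series whose coefficients have absolute sum at most $1$; with the leftover probability we output a fair sign.

We need one result on Bernoulli factories \cite[Theorem~1]{NP05}. There is an algorithm that, from independent Bernoulli$(p)$ variables with unknown $p\in[0,5/12]$, produces a Bernoulli$(2p)$ variable, and the number of inputs it uses has an exponential tail, uniformly in $p$. In the martingale implementation of \cite{LKPR11}, it inspects its inputs only when their number $k$ is a power of two, and then evaluates explicit sums of $O(k)$ terms. Its running time is thus linear in the number of inputs.

\begin{lemma}\label{lem:convert}
There are procedures that produce, without knowledge of $x$,
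\begin{enumerate}[label=(\alph*)]
\item an $x$-coin from independent $\cN(x,1)$ variables, for $|x|\le1/4$;
\item an $x$-coin from independent Poisson$(x)$ variables, for $0\le x\le1/4$;
\item an $\cN(x,1)$ variable from independent $x$-coins, for $|x|\le1$.
\end{enumerate}
There is an absolute integer constant $C_*$ such that, for each procedure and each integer $M\ge1$, a supply of $C_*M$ inputs yields $M$ independent outputs except with probability $e^{-M}$. The expected time is $O(M)$.
\end{lemma}

\begin{proof}
We first turn $s$-coins into a $2s$-coin, for $|s|\le1/4$. The success probability is $p=(1+s)/2\in[3/8,5/8]$. Thinning, doubling and complementing give successively
\[
p\to\tfrac23p\to\tfrac43p\to1-\tfrac43p\to\tfrac34-p\to\tfrac32-2p\to2p-\tfrac12=\tfrac{1+2s}2 ,
\]
and both doublings are applied to probabilities at most $5/12$.

(a) Given $Y\sim\cN(x,1)$, toss a coin with conditional mean $\sin Y$. This is an $s$-coin with $s=e^{-1/2}\sin x$. Now $x=\arcsin\bigl(\tfrac12e^{1/2}\cdot2s\bigr)$ is a power series in $2s$ with nonnegative, geometrically decaying coefficients. Their sum is $\arcsin(e^{1/2}/2)<1$.

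(b) Output $+1$ if the Poisson variable is nonzero, and a fair sign otherwise. This is an $s$-coin with $s=1-e^{-x}$, and $x=\sum_{k\ge1}(2s)^k/(k2^k)$. The coefficients sum to $\log2<1$.

(c) Draw a fair sign $\chi$ and $Z\sim\cN(1,1)$. If $Z>0$, toss a Poisson$(2Z)$ number of coins, and output $\chi Z$ if all of them equal $\chi$. In all other cases start again. If $\varphi$ is the standard normal density, one trial outputs $z$ with density
\[
\tfrac12\varphi(|z|-1)\,e^{-|z|+xz}=\tfrac12e^{-1/2}\varphi(z)e^{xz}.
\]
So the output is $\cN(x,1)$, and a trial succeeds with probability at least $e^{-1/2}/2$.

Uniform exponential tails are preserved under these compositions (see \cite[Proposition~12]{NP05}). A Chernoff bound gives the final statement.
\end{proof}

Our algorithms use finite supplies of inputs, and abort with an arbitrary output if a supply runs out. We analyze them with unlimited supplies and then add the probability of running out to the total variation error. When the precision is $N$, an error is called \emph{negligible} if it is $O(ne^{-cN})$.

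\section{Local Expansions}\label{sec:local}

This section represents marginals as expectations of random monomials in the parameters. For a query $\pi=(\tau,v,a)$ let
\[
\ell_\pi(\theta)=\log\frac{\mu_\theta^\tau(\sigma_v=a)}{\mu_\theta^\tau(\sigma_v=0)} .
\]
By Lemma~\ref{lem:basic}, $|\ell_\pi|\le\log(1/b)$ on $\cB$. For a multi-index $\beta$ we write $x^\beta=\prod_ix_i^{\beta_i}$ and $|\beta|=\sum_i\beta_i$.

\begin{proposition}\label{prop:local}
There are constants $\rho_0\in(0,\delta/4]$ and $s>0$, and a randomized procedure with the following properties. Its input is a vector $\theta\in\cB_{\delta/4}$ and a \emph{root}, which is a feature $i$ or a query $\pi$. A \emph{run} returns $\chi\in\{-1,0,1\}$, a multi-index $\beta$, and an integer $t>|\beta|$.
\begin{enumerate}[label=(\alph*)]
\item For all $x$ with $\|x\|_\infty\le\rho_0$,
\[
m_i(\theta+x)=4\,\E_i\bigl[\chi\,(x/\rho_0)^\beta\bigr],\qquad
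\ell_\pi(\theta+x)=\hat\ell_\pi+s\,\E_\pi\bigl[\chi\,(x/\rho_0)^\beta\bigr],
\]
where $\hat\ell_\pi=O(1)$ can be computed in time $O(1)$.
\item $\E\,2^t\le3$, and a run takes expected time $O(1)$.
\item Every feature occurring in $\beta$ lies within distance $O(t)$ of the root. If the root is $(\tau,v,a)$, each such feature involves a vertex that is free under $\tau$.
\item For each fixed $R$, the outcomes with $\chi\ne0$ and $t\le R$ can be listed, with their probabilities, in time $O_R(1)$.
\end{enumerate}
\end{proposition}

By (a), the rows of the symmetric matrix $\Sigma(\theta)$ have absolute sum at most $4/\rho_0$. Together with Lemma~\ref{lem:basic}, this gives
\begin{equation}\label{eq:cov}
c_0\Id\preceq\Sigma(\theta)\preceq(4/\rho_0)\Id\qquad(\theta\in\cB_{\delta/4}).
\end{equation}

\subsection{Decay of correlations}
Let $w(D)$ be the supremum, over $\theta\in\cB$ and all queries $(\tau,v,a)$, of the $W_1$ distance between the marginals of $\mu_\theta^{\tau,v\mapsto a}$ and $\mu_\theta^{\tau,v\mapsto0}$ on the vertices at distance at least $D$ from $v$. We will use the following fact twice. If two pinnings on the same set differ at $j$ vertices, they are joined by a path of at most $2j$ pinnings in which each step changes one spin to or from $0$.

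\begin{lemma}\label{lem:decay}
We have $w(D)=O(e^{-cD})$. Moreover, for every $\eta>0$ there is $\rho(\eta)\in(0,\delta/4]$ such that, given $\theta\in\cB_{\delta/4}$ and a query $\pi$, one can deterministically compute in time $O_\eta(1)$ a number $\hat\ell_\pi$ with
\[
|\ell_\pi(\theta+x)-\hat\ell_\pi|\le\eta\qquad\text{whenever }\|x\|_\infty\le\rho(\eta).
\]
\end{lemma}

\begin{proof}
Let $r_0=\lceil4C_0\rceil$. In an optimal coupling of the two measures, some sphere around $v$ of radius between $1$ and $r_0$ has at most $1/4$ disagreements in expectation. Given the spins on this sphere, the law outside it is unchanged if we pin the free interior vertices, including $v$, to $0$. Join the two configurations on the sphere by a path as above. Each step compares the two measures of a query at a vertex of the sphere. Hence $w(D+r_0)\le2\cdot\frac14\,w(D)$ for $D\ge1$, which proves the first claim.

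For the second, take any parameter vector in $\cB$. We pin the free vertices at distance exactly $D$ from $v$ to $0$, one at a time. Let $\tau'$ be the current pinning and suppose that $k$ of these vertices remain. One of them, say $z$, satisfies
\[
\bigl|\mu^{\tau',v\mapsto a}(\sigma_z=0)-\mu^{\tau',v\mapsto0}(\sigma_z=0)\bigr|\le w(D)/k .
\]
Pinning $z$ changes $\ell$ by the logarithm of the ratio of these two probabilities, which is at most $w(D)/(bk)$ in absolute value. The total change is at most $w(D)(1+D\log\Delta)/b$, and we choose $D$ to make this at most $\eta/2$.

Once the sphere is pinned, $\ell$ can be computed by enumeration in the ball, and it is $O_D(1)$-Lipschitz in the parameters for the sup norm. Let $\hat\ell_\pi$ be its value at $\theta$, and take $\rho(\eta)$ small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
Fix $r\ge2$ with $w(r)\le1/200$. We will choose small constants $s$, $\eta$, $\rho_0$, in this order, with $\rho_0\le\rho(\eta)$. In Steps 1 and 2, the constants in $O(\cdot)$ do not depend on these three. Put $e_\pi=\ell_\pi(\theta+x)-\hat\ell_\pi$, so that $|e_\pi|\le\eta$ for $\|x\|_\infty\le\rho_0$.

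\medskip\noindent\textbf{Step 1: a recursion.}
Fix $\pi=(\tau,v,a)$. Let $U$ and $S$ be the sets of free vertices at distance less than $r$ and exactly $r$ from $v$. For an assignment $\xi$ on $S$ such that $\tau\cup\xi$ is a pinning, define
\[
\psi(\xi)=\log\frac{\mu_{\theta+x}(\tau,0_U,\xi)}{\mu_{\theta+x}(\tau,0_U,0_S)} .
\]
If $\xi_z\ne0$ and $\xi'$ is $\xi$ with the spin at $z$ replaced by $0$, then
\[
\psi(\xi)-\psi(\xi')=\ell_{\pi'}(\theta+x),\qquad\text{where }\pi'=(\tau\cup0_U\cup\xi_{S\setminus z},\,z,\,\xi_z).
\]
We call these $O(1)$ queries $\pi'$ the \emph{children} of $\pi$. Setting the spins of $\xi$ to $0$ in a fixed order writes $\psi(\xi)$ as a sum of such terms. Let $\hat\psi(\xi)$ be the same sum with $\hat\ell$ in place of $\ell$. Then $\psi-\hat\psi$ is a known linear function of the $e_{\pi'}$.

For an assignment $\zeta$ on $U$, let $H(\zeta,\xi)=\sum_{i:S_i\cap U\ne\emptyset}(\theta_i+x_i)\phi_i(\tau,\zeta,\xi)$. Features that meet $U$ vanish when $\zeta=0_U$, so
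\begin{equation}\label{eq:rec}
\ell_\pi(\theta+x)=\log\sum_{\zeta,\xi:\,\zeta_v=a}e^{\psi(\xi)+H(\zeta,\xi)}-\log\sum_{\zeta,\xi:\,\zeta_v=0}e^{\psi(\xi)+H(\zeta,\xi)},
\end{equation}
where the sums are over those $(\zeta,\xi)$ for which $\tau\cup\zeta\cup\xi$ is a pinning. Regard the right side as a function of the $O(1)$ variables $e_{\pi'}$ and $x_i$ that occur in it. It is holomorphic and bounded on a complex polydisc of constant radius, since there every exponent changes by at most $1/2$. Hence its Taylor coefficients of degree $d$ have absolute sum $O(C^d)$.

\medskip\noindent\textbf{Step 2: the linear term is small.}
Normalize the terms of the two sums in \eqref{eq:rec} at $e=0$, $x=0$ to probability measures, and let $\hat\nu_a,\hat\nu_0$ be their marginals on $S$. These are within $O(\eta)$ of the marginals of $\mu_\theta^{\tau,v\mapsto a}$ and $\mu_\theta^{\tau,v\mapsto0}$. Thus $W_1(\hat\nu_a,\hat\nu_0)\le1/100$ for small $\eta$. Compute an optimal coupling, and join each coupled pair by a path that changes spins to or from $0$. This gives numbers $f_{\pi'}$ with $\sum_{\pi'}|f_{\pi'}|\le1/50$ such that, for every function $F$,
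\[
\sum_\xi(\hat\nu_a-\hat\nu_0)(\xi)F(\xi)=\sum_{\pi'}f_{\pi'}\bigl(F(\xi)-F(\xi')\bigr),
\]
where on the right $(\xi,\xi')$ is the pair that defines $\pi'$.

For $F=\psi-\hat\psi$, the left side is the part of \eqref{eq:rec} that is linear in $e$. On the right, $F(\xi)-F(\xi')$ equals $e_{\pi'}$ plus the known number $\hat\ell_{\pi'}-\hat\psi(\xi)+\hat\psi(\xi')$. Therefore
\begin{equation}\label{eq:lin}
e_\pi=c_\pi+\sum_{\pi'}f_{\pi'}e_{\pi'}+R_\pi(e,x),
\end{equation}
where $c_\pi$ is known and $R_\pi$ collects the Taylor terms that are linear in $x$ or have degree at least $2$. Evaluating at $x=0$ shows that $c_\pi=O(\eta)$.

Rescale by $y_\pi=e_\pi/s$ and $X=x/\rho_0$, with $\eta,\rho_0\le s$. Then \eqref{eq:lin} reads $y_\pi=P_\pi((y_{\pi'})_{\pi'},X)$ for a power series $P_\pi$. Define the norm $\|P\|$ as the sum of the absolute values of the coefficients, with weight $4^d$ in degree $d$. We have
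\[
\|P_\pi\|\le O(\eta/s)+4/50+O(\rho_0/s)+O(s).
\]
So we can choose the constants to make $\|P_\pi\|\le1/2$, and then also $|y_\pi|\le1$.

A vertex marginal equals $e^{\ell_{(\emptyset,v,a)}}/(1+\sum_{a'\ne0}e^{\ell_{(\emptyset,v,a')}})$. An edge marginal is a product of two expressions of this kind, the second with one endpoint pinned. Hence $m_i(\theta+x)/4$ is a power series $P_i$ in $O(1)$ variables $y_\pi$, with $\|P_i\|\le1/4+O(s)\le1/2$.

\medskip\noindent\textbf{Step 3: the branching process.}
A run grows a tree from its root. To expand a node with series $P$, select each monomial of $P$ with probability equal to the absolute value of its coefficient. With the remaining probability, \emph{kill} the node. Each factor $y_{\pi'}$ of the selected monomial, counted with multiplicity, becomes a new node and is expanded independently. Each factor $X_j$ becomes a leaf labeled $j$. Let $t$ be the total number of nodes and leaves, and let $\beta$ count the labels of the leaves. Let $\chi$ be the product of the signs of the selected coefficients, or $0$ if some node was killed.

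Let $t_k$ count the first $k$ generations. By induction on $k$, for every root,
\[
\E\,2^{t_k}\le2(1+\|P\|)\le3,
\]
because each factor of the selected monomial contributes at most $4$. Thus $\E\,2^t\le3$.

If we stop at generation $k$ and replace each unexpanded node $\pi'$ by the number $y_{\pi'}$, the resulting signed product has mean $y_\pi$, or $m_i(\theta+x)/4$ for a feature root. The product is bounded by $1$ and the tree is almost surely finite, so letting $k\to\infty$ proves (a).

To expand a node, first propose a degree $d$ with probability $2^{-d-1}$. This is at least the absolute sum of the coefficients of degree $d$. Compute those coefficients in time polynomial in $d$, and then select one of them or kill the node, with the appropriate conditional probabilities. The pinning at a node is stored as a list of changes along its ancestry, so a lookup costs $O(t)$. This proves (b). Each generation moves a bounded distance and extends the pinning, which gives (c). For (d), enumerate the trees of size at most $R$ with no killed node. \qed

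\section{Gradient Descent on Readings}\label{sec:descent}

Theorem~\ref{thm:main} follows from the next two statements.

\begin{theorem}\label{thm:reading}
Under Assumption~\ref{ass:main} there is a constant $C$ such that, for every integer $N\ge C\log(n/\eps)$, one can sample from $\cN(\theta^*,N^{-1}\Id)$ with total variation error $\eps$ in expected time $O(nN\log(nN/\eps))$.
\end{theorem}

\begin{proposition}\label{prop:final}
Given a reading of $\theta^*$ at precision $N$, one can sample from $\mu_{\theta^*}$ with negligible error in expected time $O(nN+n\log n)$. The time bound holds for an arbitrary input vector.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N=\lceil C\log(n/\eps)\rceil$ with $C$ large. Apply Theorem~\ref{thm:reading} with error $\eps/2$, and then Proposition~\ref{prop:final}.
\end{proof}

\subsection{Reading the moment map}
The key estimate says that, once a sparse linear map is subtracted, the moment map can be read at a much higher precision than its argument.

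\begin{proposition}\label{prop:moment}
For every $\omega\in(0,1)$ there are a constant $\rho\in(0,\delta/4]$ and an algorithm with the following properties. The input is $\theta\in\cB_{\delta/4}$ and a reading at precision $N$ of an unknown vector $x$ with $\|x\|_\infty\le\rho$. The output is a symmetric matrix $Q$, with $O(1)$ nonzero entries per row, and a vector $U$. Up to a negligible total variation error,
\[
\|Q-\Sigma(\theta)\|_{\mathrm{op}}\le\omega
\qquad\text{and, conditionally on }Q,\qquad
U\sim\cN\Bigl(m(\theta+x)-Qx,\ \frac{\omega^2}{N}\Id\Bigr).
\]
The expected time is $O(nN)$, even if the reading is replaced by an arbitrary vector. All constants may depend on $\omega$.
\end{proposition}

\begin{proof}
We may assume that $N$ is an integer larger than a suitable constant. Put
\[
\omega_1=\frac{\omega}{4C_*^{3/2}},\qquad L=\frac4{\rho_0\omega_1},\qquad\eta=\frac1{64L}.
\]
By Proposition~\ref{prop:local}(b), there is a constant $R$ with $\E_i[t;\,t>R]\le\eta/8$ for every feature $i$. For a run from the root $i$, let $\gamma=\beta+\mathbf e_i$, where $\mathbf e_i$ is the $i$th unit vector. Note that $|\gamma|\le t$.

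\medskip\noindent\textbf{Step 1: ordering the features.}
Let $W_{ij}=\Pr_i(t>R,\ \gamma_j\ge1)$. Every row of $W$ has sum at most $\eta/8$, but its column sums may be large. We construct a total order on $I$ such that
\begin{equation}\label{eq:order}
\sum_{i\succeq j}W_{ij}\le\eta\qquad\text{for all }j\in I .
\end{equation}
Let $I'$ be the set of features not yet placed, and call $\sum_{i\in I'}W_{ij}$ the \emph{load} of $j\in I'$. The average load is at most $\eta/8$, so at least half of the loads are at most $\eta/4$. Estimate all the loads using $N$ fresh runs from each $i\in I'$. Place next in the order every $j\in I'$ whose estimate is at most $\eta/2$. Abort if this removes fewer than half of $I'$, and otherwise repeat.

Each estimate is $1/N$ times a sum of independent indicators. By Chernoff bounds, except with probability $|I'|e^{-cN}$, we remove every $j$ with load at most $\eta/4$ and none with load greater than $\eta$. The sizes $|I'|$ sum to at most $2|I|$. So this step takes expected time $O(nN)$ and achieves \eqref{eq:order} except with negligible probability. We now fix such an order. All later runs are fresh.

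\medskip\noindent\textbf{Step 2: separating the linear part.}
Let $A_\gamma$ be the coefficient of $x^\gamma$ in the Taylor series of $A(\theta+x)$. Since $m_i=\partial_iA$, Proposition~\ref{prop:local}(a) shows that, for \emph{every} $i$ with $\gamma_i\ge1$,
\[
\gamma_iA_\gamma=4\rho_0^{1-|\gamma|}\,\E_i[\chi;\ \beta+\mathbf e_i=\gamma].
\]
We use this identity with $i$ equal to the last element of the support of $\gamma$. Accordingly, call a run from $i$ \emph{retained} if $\chi\ne0$ and $i$ is the last element of the support of $\gamma$. The coefficient of $x^{\gamma-\mathbf e_j}$ in $m_j(\theta+x)$ is $\gamma_jA_\gamma$. Hence, for $\|x\|_\infty\le\rho_0$,
\begin{equation}\label{eq:sym}
m_j(\theta+x)=\sum_{i\in I}\E_i\Bigl[4\chi\,\frac{\gamma_j}{\gamma_i}\,(x/\rho_0)^{\gamma-\mathbf e_j};\ \text{retained},\ \gamma_j\ge1\Bigr].
\end{equation}

The runs with $|\gamma|=1$ contribute $m_j(\theta)$. Those with $|\gamma|=2$ and $t\le R$ contribute a linear function, which we call $(Qx)_j$. It is the gradient of a quadratic form, so $Q$ is symmetric. By Proposition~\ref{prop:local}(c) and (d), $Q$ has $O(1)$ nonzero entries per row and can be computed in time $O(n)$. Call all other retained runs \emph{exceptional}, and let $r_j(x)$ be their contribution. Thus
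\[
m(\theta+x)-Qx=m(\theta)+r(x).
\]

By Proposition~\ref{prop:local}(c) and \eqref{eq:order}, there is a constant $B\ge1$ with $\sum_i\Pr_i(\text{retained},\ \gamma_k\ge1)\le B$ for all $k$. Indeed, runs with $t\le R$ can reach $k$ from only $O(1)$ roots, and a retained run with $\gamma_k\ge1$ has root $i\succeq k$. Now set
\[
\kappa=\min\Bigl\{\frac14,\frac1{192LB}\Bigr\},\qquad\rho=\frac{\kappa\rho_0}4,\qquad y=\frac x{4\rho},
\]
so that $\|y\|_\infty\le1/4$ and $x/\rho_0=\kappa y$. For an exceptional run from $i$, define
\[
p_j=L\,\frac{\gamma_j}{\gamma_i}\,\kappa^{|\gamma|-2},\qquad p=\sum_jp_j\le L|\gamma|\kappa^{|\gamma|-2}\le2L .
\]
For other runs let $p_j=0$. Then \eqref{eq:sym} gives
\begin{equation}\label{eq:r}
r_j(x)=4\rho\omega_1\sum_i\E_i\bigl[\chi\,p_j\,y^{\gamma-\mathbf e_j};\ \gamma_j\ge1\bigr].
\end{equation}
An exceptional run with $|\gamma|=2$ has $t>R$. Also $d\,2^d\kappa^{d-2}\le24\kappa$ for $d\ge3$. Hence, by \eqref{eq:order}, for every $k\in I$,
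\begin{equation}\label{eq:load}
\sum_i\E_i\bigl[p\,2^{|\gamma|};\ \gamma_k\ge1\bigr]\le L(8\eta+24\kappa B)\le\frac14 .
\end{equation}
The linear part of $r(x)$ is $(\Sigma(\theta)-Q)x$. By \eqref{eq:r} and \eqref{eq:load}, the rows of this symmetric matrix have absolute sum at most $\omega_1\le\omega$. This proves the claim about $Q$.

\medskip\noindent\textbf{Step 3: reading the remainder.}
The input gives a reading of $y$ at precision $16\rho^2N$. Split it into readings of precision $1$. By Lemma~\ref{lem:convert}(a), we obtain a supply of $M=\lfloor16\rho^2N/C_*\rfloor$ independent $y_k$-coins for every $k$.

Repeat the following experiment $M$ times. From each root $i$, make a Poisson$(2L)$ number of runs. Assign each run to the feature $j$ with probability $p_j/(2L)$, and discard it with the remaining probability. Give a run assigned to $j$ the sign $\chi$ times a $y^{\gamma-\mathbf e_j}$-coin, formed as a product of unused coins from the supplies. For each $j$, count the runs assigned to $j$ with each sign.

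With unlimited supplies, the marking theorem for Poisson processes shows that all these counts are independent Poisson variables, across features, signs and repetitions. By \eqref{eq:r} and \eqref{eq:load}, their means $\lambda_j^\pm$ satisfy
\[
\lambda_j^+-\lambda_j^-=\frac{r_j(x)}{4\rho\omega_1},\qquad\lambda_j^++\lambda_j^-\le\frac14 .
\]
The total number $T_k$ of $y_k$-coins used is compound Poisson, and \eqref{eq:load} gives $\E\,2^{T_k}\le e^{M/4}$. Hence $\Pr(T_k>M)\le(e^{1/4}/2)^M$, and the supplies suffice except with negligible probability.

By Lemma~\ref{lem:convert}(b), the counts yield $\lambda_j^+$-coins and $\lambda_j^-$-coins. A fair choice between a $\lambda_j^+$-coin and a negated $\lambda_j^-$-coin is an $r_j(x)/(8\rho\omega_1)$-coin. By Lemma~\ref{lem:convert}(c), we get $\lfloor M/C_*^2\rfloor\ge8\rho^2N/C_*^3$ independent unit-variance Gaussians with this mean. Their average, rescaled, is a reading of $r_j(x)$ at precision at least
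\[
\frac{8\rho^2N/C_*^3}{(8\rho\omega_1)^2}=\frac{2N}{\omega^2}.
\]
These readings are independent across $j$.

\medskip\noindent\textbf{Step 4: reading the constant term.}
This step uses no coins from the supplies. Make a run from $j$. Output $\chi$ if $\chi\ne0$ and $\beta=0$, and a fair sign otherwise. This is an $m_j(\theta)/4$-coin. With $O(N)$ fresh runs for each $j$, Lemma~\ref{lem:convert}(c) gives a reading of $m(\theta)$ at precision at least $2N/\omega^2$. Let $U$ be the sum of the two readings, with independent noise added to make its variance exactly $\omega^2/N$ in each coordinate.

The algorithm makes $O(nN)$ runs in expectation, and its supplies have total size $O(nN)$. This gives the time bound for any input vector.
\end{proof}

\subsection{One round of descent}
Fix the constants
\[
h=\rho_0/4,\qquad g=hc_0/8,\qquad\omega=c_0/8,
\]
and let $\rho$ be given by Proposition~\ref{prop:moment}. Then $h\omega=g$, and by \eqref{eq:cov},
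\begin{equation}\label{eq:contract}
0\preceq\Id-h\Sigma(\theta)\preceq(1-8g)\Id\qquad(\theta\in\cB_{\delta/4}).
\end{equation}
In Algorithm~\ref{alg:round}, $\xi$ and $\xi'$ are fresh standard Gaussian vectors.

\begin{algorithm}[ht]
\caption{One round of gradient descent on a reading}\label{alg:round}
\begin{algorithmic}[1]
\Require A reading $Y$ at precision $N$.
\State Split $Y$ into readings $Y^1,Y^2,Y^3$ at precisions $gN$, $gN$, $(1-2g)N$.
\ForAll{$i\in I$}
\If{$\theta_i^-+\delta/2\le Y_i^1\le\theta_i^+-\delta/2$}
\State $\hat\theta_i\gets Y^1_i$.
\Else
\State Let $\hat\theta_i$ be the point of $[\theta_i^-+\delta,\theta_i^+-\delta]$ nearest to $Y^1_i$.
\State Replace $Y_i^2,Y_i^3$ by fresh Gaussians with mean $\hat\theta_i$ and the same variances.
\EndIf
\EndFor
\State Obtain $(Q,U)$ from Proposition~\ref{prop:moment}, applied to $\hat\theta$ and the reading $Y^2-\hat\theta$.
\State $Z\gets\hat\theta+(\Id-hQ)(Y^3-\hat\theta)-h(U-m^*)$.\label{line:Z}
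\State Put $\Gamma=(\Id-hQ)^2/(1-2g)+g\,\Id$.
\State $Z'\gets Z+N^{-1/2}(\Id-\Gamma)^{1/2}\xi$, truncating the Taylor series in $\Gamma$ at degree $N$.
\State \Return $\theta^0+\Pi(Z'-\theta^0)+N^{-1/2}(\Id-\Pi)\xi'$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:round}
Let $\theta\in\R^I$ and $Y\sim\cN(\theta,N^{-1}\Id)$. Up to a negligible error, the output of Algorithm~\ref{alg:round} is a mixture of laws $\cN(\theta',N^{-1}\Id)$ with
\[
\|\theta'-\theta^*\|_2\le(1-8g)\|\theta-\theta^*\|_2 .
\]
The expected time is $O(nN)$ for any input vector.
\end{lemma}

\begin{proof}
Except with negligible probability, $\|Y^1-\theta\|_\infty\le\rho\le\delta/4$. Condition on such a value of $Y^1$. Define $\bar\theta_i=\hat\theta_i$ at the coordinates that were replaced, and $\bar\theta_i=\theta_i$ at the others. Then $Y^2$ and $Y^3$ are independent readings of $\bar\theta$. Moreover $\hat\theta,\bar\theta\in\cB_{\delta/4}$, and $x=\bar\theta-\hat\theta$ satisfies $\|x\|_\infty\le\rho$.

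If coordinate $i$ was replaced because $Y_i^1>\theta_i^+-\delta/2$, then $\theta_i>\theta_i^+-\delta=\bar\theta_i\ge\theta^*_i$. The other case is symmetric. Hence $\|\bar\theta-\theta^*\|_2\le\|\theta-\theta^*\|_2$.

Up to a negligible error, we may assume the conclusion of Proposition~\ref{prop:moment}, with $gN$ in place of $N$. Condition on $Q$. The vectors $Y^3$ and $U$ are independent Gaussians, so $Z$ in line~\ref{line:Z} is Gaussian. Its mean is
\[
\hat\theta+(\Id-hQ)x-h\bigl(m(\bar\theta)-Qx-m^*\bigr)=\bar\theta-h\bigl(m(\bar\theta)-m^*\bigr),
\]
which does not depend on $Q$. Since $h^2\omega^2/g=g$, its covariance is $\Gamma/N$. By \eqref{eq:contract},
\[
\|\Id-hQ\|_{\mathrm{op}}\le1-8g+h\omega\le1-2g,
\qquad\text{and so}\qquad0\preceq\Gamma\preceq(1-g)\Id .
\]
The truncated series therefore approximates $(\Id-\Gamma)^{1/2}$ to within $(1-g)^N$ in operator norm. Consequently $N\Cov(Z')$ is within $O((1-g)^N)$ of $\Id$. Replacing it by $\Id$ changes the law of $Z'$ by $O(\sqrt n\,(1-g)^N)$ in total variation, which is negligible.

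After this replacement, the output is a reading at precision $N$ of
\[
\theta'=\theta^0+\Pi\bigl(\bar\theta-h(m(\bar\theta)-m^*)-\theta^0\bigr).
\]
By Assumption~\ref{ass:main}(ii),
\[
\theta'-\theta^*=\Pi\bigl(\bar\theta-\theta^*-h(m(\bar\theta)-m(\theta^*))\bigr)=\Pi(\Id-h\bar\Sigma)(\bar\theta-\theta^*),
\]
where $\bar\Sigma$ is the average of $\Sigma$ over the segment from $\theta^*$ to $\bar\theta$. This segment lies in $\cB_{\delta/4}$, so \eqref{eq:contract} gives the contraction.

Finally, $\hat\theta\in\cB_{\delta/4}$ for every input, and the truncated series requires $O(N)$ sparse matrix-vector products. This gives the time bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reading}]
Start from a reading of the center of $\cB$, which is at distance $O(\sqrt n)$ from $\theta^*$, and perform $T$ rounds. By Lemma~\ref{lem:round} and induction, the output is within $O(Tne^{-cN})$ of a mixture of laws $\cN(\theta,N^{-1}\Id)$ with $\|\theta-\theta^*\|_2=O(\sqrt n\,(1-8g)^T)$. Each of these laws is within $\sqrt N\,\|\theta-\theta^*\|_2$ of $\cN(\theta^*,N^{-1}\Id)$ in total variation. A choice $T=O(\log(nN/\eps))$ makes this at most $\eps/2$. The first error is at most $\eps/2$ when $N\ge C\log(n/\eps)$ and $C$ is large.
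\end{proof}

\subsection{From a reading to a sample}
We sample the spins one at a time. To avoid exhausting any supply of coins, we always treat next the vertex that has been used most. This is the greedy strategy for the cup game \cite{DS87}.

\begin{proof}[Proof of Proposition~\ref{prop:final}]
Split the reading into two halves, and let $\hat\theta$ be the point of $\cB_\delta$ nearest to the first. Except with negligible probability, $y=(\theta^*-\hat\theta)/\rho_0$ satisfies $\|y\|_\infty\le1/4$. By Lemma~\ref{lem:convert}(a), the second half provides $M=\Theta(N)$ independent $y_i$-coins for each $i$. We apply Proposition~\ref{prop:local} at $\hat\theta$.

\medskip\noindent\textbf{Sampling one spin.}
Let $v$ be free under $\tau$. For each allowed spin $a\ne0$ we have $\ell_{(\tau,v,a)}(\theta^*)=\hat\ell_a+sz_a$, where $\hat\ell_a$ is known and $z_a=\E[\chi y^\beta]$. One run yields a $z_a$-coin and uses at most $|\beta|$ coins from the supplies. Put $\hat\ell_0=z_0=0$, and let $L_0$ be a constant bounding all $|\hat\ell_a|$.

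Repeat the following trial until it succeeds. Pick an allowed spin $a$ uniformly at random. With probability $e^{\hat\ell_a-L_0}$, toss a Poisson$(2s)$ number of $z_a$-coins and accept $a$ if all of them equal $+1$. Given $a$, the acceptance probability is $e^{\hat\ell_a+sz_a-L_0-s}$. So the accepted spin has exactly the law of $\sigma_v$ under $\mu_{\theta^*}^\tau$.

A trial succeeds with probability bounded below, whatever the coins are. By Proposition~\ref{prop:local}(b), the expected time is $O(1)$, and the number $X$ of supplied coins used satisfies $\E\,e^{c_1X}\le2$ for a constant $c_1>0$. This holds conditionally on all earlier steps.

\medskip\noindent\textbf{Choosing the next vertex.}
Whenever a $y_i$-coin is used, charge it to a vertex of $S_i$ that was free at the start of the current step. Such a vertex exists by Proposition~\ref{prop:local}(c). At each step, sample and pin a free vertex of largest accumulated charge. A priority queue adds expected time $O(n\log n)$.

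With unlimited supplies, each spin has the correct conditional law given the entire past. Hence $\mu^\tau_{\theta^*}(\sigma)$ is a martingale for every $\sigma$, and the final configuration has law $\mu_{\theta^*}$.

Let $\Phi$ be the sum of $e^{c_1\cdot\text{charge}}$ over the free vertices, so that initially $\Phi=n$. Suppose the largest charge before a step is $H$ and the step uses $X$ coins. The new charges increase $\Phi$ by at most $e^{c_1H}(e^{c_1X}-1)$, which has conditional mean at most $e^{c_1H}$. Pinning the chosen vertex decreases $\Phi$ by at least $e^{c_1H}$. Thus $\Phi$ is a nonnegative supermartingale.

By the maximal inequality, the probability that some free vertex ever begins a step with charge at least $M/4$ is at most $ne^{-c_1M/4}$. The probability that some step uses at least $M/4$ coins is at most $2ne^{-c_1M/4}$. Outside these negligible events every vertex ends with charge less than $M/2$. Since $|S_i|\le2$, no supply runs out.
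\end{proof}

\section{Algorithmic Applications}

\subsection{Independent sets, Ising models, and matchings}
The required bounds on coupling independence are known in essence \cite{CF24,CG24}. We need them with nonuniform parameters, so Appendix~\ref{app:ci} includes proofs.

\begin{lemma}\label{lem:ci}
On graphs of maximum degree at most $\Delta$, where $\Delta\ge3$, the following models are coupling independent, with a constant that depends only on $\Delta$ and on $\lambda$ or $J$:
\begin{enumerate}[label=(\alph*)]
\item the hard-core model with fugacities $\lambda_v\le\lambda<\lambda_c(\Delta)$;
\item the Ising model with arbitrary fields and couplings $|J_e|\le J$, where $(\Delta-1)\tanh J<1$;
\item the hard-core model on the line graph, with fugacities $\lambda_e\le\lambda<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hc}]
Take $\phi_v=\sigma_v$, $\theta_v=\log\lambda_v$ and $\theta^0=0$. If all fugacities lie in $[\delta,(1-\delta)\lambda_c]$, then by Lemma~\ref{lem:ci}(a) the box
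\[
\cB=\bigl[\log(\delta/2),\ \log((1-\delta/2)\lambda_c)\bigr]^V
\]
satisfies Assumption~\ref{ass:main} with a constant margin. For marginals we take $\Pi=\Id$ and $m^*=m$. For a density we let $\Pi$ project onto constant vectors and take $m^*=\alpha\mathbf1$. This proves (2).

For the remaining claims we bound the fugacities. They exist because the prescribed moments lie in the interior of the feasible set: $G$ can be colored with $\Delta+1$ colors, or with $2$ in the bipartite case. Let $N^+(v)$ be the closed neighborhood of $v$. Then
\begin{equation}\label{eq:fug}
m_v=\lambda_v\Pr\bigl(\sigma\cap N^+(v)=\emptyset\bigr),
\qquad\text{so}\qquad
\lambda_v\Bigl(1-\sum_{u\in N^+(v)}m_u\Bigr)\le m_v\le\lambda_v .
\end{equation}
As in \cite{ACCMS26}, if $\delta\le m_v\le(1-\delta)\alpha_c$ for all $v$, this gives
\[
\delta\le\lambda_v\le\frac{(1-\delta)\alpha_c}{1-(\Delta+1)\alpha_c}=(1-\delta)\lambda_c .
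\]
Summing \eqref{eq:fug} over $v$ gives the same bounds for a prescribed density, which proves (1).

Finally let $G$ be bipartite, with all $m_v\le a:=(1-\delta)/\Delta$. The neighbors of $v$ lie on one side, so by the FKG inequality their vacancies are positively correlated in $G-v$. Given that $v$ is vacant, each of them is vacant with probability at least $(1-2a)/(1-a)$. Hence
\[
\lambda_v\le\frac a{1-a}\Bigl(\frac{1-a}{1-2a}\Bigr)^{\Delta}.
\]
The right side is strictly increasing in $a$ and equals $\lambda_c(\Delta)$ at $a=1/\Delta$. So (2) applies with a smaller value of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
(1) Write the Ising spins as $2\sigma_v-1$ and use the features $\sigma_v$ and $\sigma_u\sigma_v$. Their means are affine functions of the given data. The parameters are $\theta_e=4J_e$ and $\theta_v=2B_v-2\sum_{e\ni v}J_e$. They lie, with a constant margin, in a bounded box on which Lemma~\ref{lem:ci}(b) applies.

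(2) The vector $m$ is in the interior of the matching polytope, so the maximum entropy distribution is a hard-core measure on the line graph. Kahn and Kayll \cite{KK97} proved that if the marginals of such a measure lie in $(1-\delta)$ times the matching polytope, then its fugacities are bounded by a function of $\delta$. They are at least $\delta$ by \eqref{eq:fug}. Apply Lemma~\ref{lem:ci}(c).
\end{proof}

\subsection{Hardness of learning the fugacities}
When all marginals are equal, the fugacity of a vertex of degree $2$ reveals approximately the length of the shortest cycle through it.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $H$ be a simple graph with $M$ edges and no isolated vertices. Choose an even $D\ge2$ with $2^D\ge M$ and $D=O(\log M)$. Replace each vertex of $H$ by a subtree of the complete binary tree of depth $D$, with one leaf at depth $D$ for each incident edge. Replace each edge of $H$ by a path of length $20D$ joining the two corresponding leaves. The resulting graph $G$ is bipartite, has maximum degree at most $3$, and has $O(M\log M)$ vertices. If $H$ has a triangle, the midpoint of some long path lies on a cycle of length at most $66D$. Otherwise every cycle of $G$ has length at least $80D$.

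Let $\lambda$ be the fugacity vector for which all marginals equal $a$. By \eqref{eq:fug}, its entries lie in $[a,2a]$. Let $v$ be the midpoint of a long path, with neighbors $u,u'$. In the hard-core model on $G-v$ with the same fugacities, each of $u,u'$ is vacant with probability $(1-2a)/(1-a)$. Both are vacant with probability $a/((1-a)\lambda_v)$. Thus
\begin{equation}\label{eq:cv}
c_v:=\Cov_{G-v}(\sigma_u,\sigma_{u'})=\frac a{(1-a)\lambda_v}-\Bigl(\frac{1-2a}{1-a}\Bigr)^2 .
\end{equation}

For two independent samples $\sigma,\sigma'$ on $G-v$ we have $2c_v=\E[(\sigma_u-\sigma'_u)(\sigma_{u'}-\sigma'_{u'})]$. Exchanging $\sigma$ and $\sigma'$ on the component of $u$ in their symmetric difference preserves their joint law. So only pairs in which $u$ and $u'$ lie in the same component contribute. For these the product is $1$, because $u$ and $u'$ are on the same side of the bipartition. Hence
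\[
2c_v=\Pr(u\text{ and }u'\text{ are connected in }\sigma\triangle\sigma').
\]

An independent set $S$ is contained in $\sigma$ with probability at most $(2a)^{|S|}$, and at least $a^{|S|}(1+2a)^{-4|S|}\ge(a/2)^{|S|}$. A path lies in $\sigma\triangle\sigma'$ exactly when it alternates between $\sigma$ and $\sigma'$, which can happen in two ways. Put $\Lambda=(a/2)^{66D}=M^{-O(1)}$. If $v$ lies on a cycle of length at most $66D$, a shortest path from $u$ to $u'$ in $G-v$ gives $c_v\ge\Lambda$. If $H$ has no triangle, we sum over the at most $2^k$ paths with $k$ vertices starting at $u$, and obtain
\[
c_v\le\sum_{k\ge80D-1}(4a)^k\le2(4a)^{79D}\le\Lambda/4
\]
for every midpoint $v$. The last inequality uses $a=2^{-20}$.

Now run the assumed algorithm with $\eps=c\Lambda$, for a small absolute constant $c$, and suppose that it succeeds with output $\hat\lambda$. By \eqref{eq:fug}, each fugacity is a ratio of two probabilities, and under the target measure both are at least $a$. So $|\hat\lambda_v-\lambda_v|=O(\eps)$, and \eqref{eq:cv} gives every $c_v$ to within $\Lambda/4$. This decides whether $H$ has a triangle. The total time is $(M\log M)^{1+o(1)}\eps^{-o(1)}=M^{1+o(1)}$.
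\end{proof}

\section{Discussion and Open Questions}
For the models treated here, knowing the moments is as useful for sampling as knowing the parameters, up to one logarithmic factor. The results have the following limitations.
\begin{enumerate}
\item On general graphs we do not treat every marginal vector with entries between $\alpha_c(\Delta)$ and $1/(\Delta+1)$, a range conjectured to be tractable in \cite{ACCMS26}. Theorem~\ref{thm:main} applies to any known box of fugacities on which coupling independence is established.
\item Our algorithm is not a simulation of the nonlinear exchange dynamics of \cite{ACCMS26}, and we prove nothing about the convergence of those dynamics. It is also considerably more complicated than their particle systems. Can a simple particle system achieve near-linear time?
\item The constants are large, because Section~\ref{sec:local} enumerates configurations in balls. It would be interesting to obtain polynomial dependence on $\Delta$, to remove the lower bound on the marginals, or to replace coupling independence by spectral independence.
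\end{enumerate}

\appendix
\section{Proof of Lemma~\ref{lem:ci}}\label{app:ci}

In each case a pinning leaves a model of the same kind on a subgraph $H$. In (a) and (b), let $D(H,v)$ be the $W_1$ distance between the two measures obtained by conditioning on the spin at $v$. By Kantorovich duality, changing the marginal of a vertex $u$ by $p$, while keeping both conditional measures fixed, moves the measure by $p\,D(H,u)$ in $W_1$.

\medskip\noindent(a) We use Weitz's recursion \cite{Wei06} with the potential of \cite{LLY13}. Let $u_1,\dots,u_k$ be the neighbors of $v$ in $H$, and let $H_j=H-\{v,u_1,\dots,u_{j-1}\}$. Let $p$ be the occupation probability of $v$ in $H$, and let $p_j$ be that of $u_j$ in $H_j$. Deleting the neighbors one at a time gives
\[
D(H,v)\le1+\sum_jp_jD(H_j,u_j),\qquad\frac p{1-p}=\lambda_v\prod_j(1-p_j).
\]
Each $u_j$ has degree at most $d=\Delta-1$ in $H_j$. Suppose that $k\le d$, and put $z=\frac1d\sum_jp_j$. By the Cauchy--Schwarz and AM--GM inequalities,
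\[
\Bigl(\sum_j\sqrt{p\,p_j}\Bigr)^2\le d^2z\,\frac{\lambda(1-z)^d}{1+\lambda(1-z)^d}.
\]
The right side is less than $1$ exactly when $\lambda(1-z)^d(d^2z-1)<1$. On $[0,1]$ the latter expression is largest at $z=1/d$, where it equals $\lambda/\lambda_c(\Delta)<1$. So $\sum_j\sqrt{p\,p_j}\le\kappa$ for some $\kappa=\kappa(\lambda,\Delta)<1$. Induction on the number of vertices gives $\sqrt p\,D(H,v)\le1/(1-\kappa)$ whenever $v$ has degree at most $d$. One more application of the recursion gives $D(H,v)\le1+\Delta/(1-\kappa)$ in general.

\medskip\noindent(b) Flipping the spin at $v$ changes the field at each neighbor $u$ by $2|J_{uv}|$. Make these changes one at a time in $H-v$. Each one changes the marginal at $u$ by at most $\tanh J$ and leaves the two conditional measures unchanged. Each $u$ has degree at most $\Delta-1$ in $H-v$. By induction, uniformly in the fields,
\[
D(H,v)\le1+\frac{\Delta\tanh J}{1-(\Delta-1)\tanh J}.
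\]

\medskip\noindent(c) Let $\nu_H$ be the measure on matchings of $H$. A vertex $v$ is matched with probability at most $\Delta\lambda/(1+\Delta\lambda)$. If it is unmatched, the matching has law $\nu_{H-v}$. If it is matched to $u$, the rest of the matching has law $\nu_{H-v-u}$. Thus
\[
W_1(\nu_H,\nu_{H-v})\le\frac{\Delta\lambda}{1+\Delta\lambda}\Bigl(1+\max_uW_1(\nu_{H-v},\nu_{H-v-u})\Bigr),
\]
and by induction $W_1(\nu_H,\nu_{H-v})\le\Delta\lambda$. Conditioning on an edge $e=uv$ gives either $\nu_{H-e}$, or $\nu_{H-u-v}$ with $e$ added. These are at distance at most $1+2\Delta\lambda$. \qed

\end{document}
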